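\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{qu}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\Ga}{\Gamma}\newcommand{\ga}{\gamma}\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}\newcommand{\om}{\omega}\newcommand{\Lam}{\Lambda}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\ov}{\overline}
\newcommand{\cU}{\mathcal U}\newcommand{\cT}{\mathcal T}\newcommand{\HH}{\mathbf H}
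\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PU}{PU}\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Galois conjugation and non-separability\\ for lattices in $\Sp(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quaternionic hyperbolic manifolds are not algebraic varieties, but we show that their finite covers can be conjugated by automorphisms of $\C$. We deduce that every lattice in $\Sp(n,1)$, $n\ge2$, has a geometrically finite subgroup that is not separable, is commensurable with a lattice that is not conjugacy separable, and is not good in the sense of Serre. We also obtain explicit hyperbolic groups that are not residually finite, and arbitrarily many non-commensurable cocompact lattices in $\Sp(n,1)$ with the same profinite completion. Nothing is assumed about the congruence kernel. The proofs combine the reciprocity law for an algebraic torus, conjugation of Shimura varieties, and a presentation of the rational points of $\Sp(n,1)$ in terms of unitary subgroups.
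\end{abstract}

\section{Introduction}

We are interested in how much of an arithmetic group is visible in its finite quotients.

\begin{qu}\label{q:main}
Let $\Ga$ be an arithmetic lattice in a simple Lie group of real rank one. Are its geometrically finite subgroups separable? Are the lattices commensurable with $\Ga$ conjugacy separable? Is $\Ga$ good?
\end{qu}

A subset of $\Ga$ is \emph{separable} if it is closed in the profinite topology, and $\Ga$ is \emph{conjugacy separable} if its conjugacy classes are separable. The group is \emph{good} if its profinite completion $\wh\Ga$ has the same cohomology, meaning that $H^*(\wh\Ga;M)\to H^*(\Ga;M)$ is an isomorphism for every finite module $M$ \cite[\S I.2.6]{serre-GC}.

Tshishiku \cite{tshishiku} showed that arithmeticity of a torus bundle group $\Z^n\rtimes_A\Z$, for $A$ hyperbolic and semisimple, is a rank one condition on an algebraic torus. He treated these groups as a solvable counterpart to rank one lattices, and to hyperbolic surface bundles in particular. As regards finite quotients, the two kinds of bundles behave alike. The groups $\Z^n\rtimes_A\Z$ are good, and all their subgroups and conjugacy classes are separable \cite{segal,serre-GC}. For closed hyperbolic 3-manifolds the three answers to Question \ref{q:main} are yes, and the same holds for cocompact arithmetic lattices of simplest type in $\SO(n,1)$. The reason is that these groups are virtually special \cite{agol,HW,MZ}. In higher rank, on the other hand, the congruence subgroup property rules out goodness \cite{GJZ}.

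For $\Sp(n,1)$ with $n\ge2$, neither tool is at hand. Property (T) prevents cubulation, and Serre's conjecture predicts an infinite congruence kernel \cite[\S3.1]{PR-survey}. To our knowledge, no part of Question \ref{q:main} had been answered for any of these lattices. We show that for all of them, all three answers are no. The cause is a Galois symmetry attached to an algebraic torus.

{\bf Standing notation.} Fix $n\ge2$, a totally real number field $k$, and a totally definite quaternion algebra $D$ over $k$. Let $\A$ be the finite adeles of $k$. Say that $a\in k^\times$ has \emph{type $v$} if it is negative at the real place $v$ and positive at the other real places. For such $a$, let $G_a$ be the isometry group of the Hermitian form
\[h_a(x,y)=a\,\bar x_0y_0+\bar x_1y_1+\cdots+\bar x_ny_n\]
on the right $D$-space $V=e_0D\oplus\cdots\oplus e_nD$. Then $G_a(k_v)\cong\Sp(n,1)$, and up to isomorphism $G_a$ depends only on $k,D,v$. Every lattice in $\Sp(n,1)$ is, after conjugation, commensurable with an arithmetic subgroup of some $G_a(k)$ \cite{corlette,GS}; see also \cite{EK}. We write $\wh G_a$ for the completion of $G_a(k)$ in the topology defined by its arithmetic subgroups.

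Fix a maximal subfield $E\subset D$, and let $T=R^1_{E/k}(G_m)$ be its norm one torus. The group
\[B=T(k)\times\Un(D^n)\]
of block diagonal matrices is contained in $G_a(k)$ for every $a$. If $W\ni e_0$ is a $D$-subspace of $V$, then $G_{a,W}\subset G_a$ denotes the subgroup acting trivially on $W^\perp$.

\begin{defn}\label{defn:lifts}
Let $a,a'$ have types $v,v'$. Suppose $t\in(E\otimes_k\A)^\times$ satisfies $a't\bar t=a$, so that conjugation by $\tau=\diag(t,1,\ldots,1)$ is an isomorphism $G_a(\A)\to G_{a'}(\A)$. We say that $(a',t)$ \emph{lifts} if this isomorphism is covered by an isomorphism of topological groups $\Theta:\wh G_a\to\wh G_{a'}$ such that
\begin{enumerate}[(a)]
\item $\Theta$ is the identity on $B$, and
\item $\Theta$ maps $G_{a,W}(k)$ into the closure of $G_{a',W}(k)$ whenever $\dim_DW\ge2$.
\end{enumerate}
\end{defn}

\begin{mainthm}[Galois conjugation]\label{thm:galois}
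Let $a$ have type $v$.
\begin{enumerate}[(i)]
\item The pair $(a,t)$ lifts for every $t\in T(\A)$.
\item For every real place $v'$ of $k$, some pair $(a',t)$ with $a'$ of type $v'$ lifts.
\end{enumerate}
\end{mainthm}

In case (i), conjugation by $\tau$ is always covered by an inner automorphism of $\wh G_a$, so the content lies in conditions (a) and (b). Together they answer Question \ref{q:main}.

\begin{mainthm}[Failure of separability]\label{thm:separability}
Let $\Ga$ be any lattice in $\Sp(n,1)$, $n\ge2$.
\begin{enumerate}[(i)]
\item $\Ga$ has a geometrically finite subgroup that is not separable. This subgroup is a free product of two real hyperbolic $4$-manifold groups, and it is quasiconvex if $\Ga$ is cocompact.
\item $\Ga$ is commensurable with a lattice that is not conjugacy separable.
\item $\Ga$ is not good.
\end{enumerate}
\end{mainthm}

In particular, each of the three properties can fail for a linear hyperbolic group. Geometric finiteness is the point of (i), since geometrically infinite non-separable subgroups already occur in $\SO(4,1)$ by work of Sun \cite{sun}.

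\begin{mainthm}[Doubles that are not residually finite]\label{thm:double}
Every cocompact lattice in $\Sp(n,1)$, $n\ge2$, has a finite-index subgroup $\Ga$ containing a subgroup $\De$ as in Theorem \ref{thm:separability}(i) such that $\Ga*_\De\Ga$ is torsion-free, hyperbolic, and not residually finite.
\end{mainthm}

The second part of Theorem \ref{thm:galois} shows that finite quotients do not detect the place $v$.

\begin{mainthm}[Non-commensurable lattices with the same finite quotients]\label{thm:twins}
Let $a,a'$ have types $v,v'$. For every arithmetic subgroup $\Ga\subset G_a(k)$ there is an arithmetic subgroup $\Ga'\subset G_{a'}(k)$ with $\wh\Ga\cong\wh{\Ga'}$. For each $n\ge2$ and each $d$, there are $d$ torsion-free cocompact lattices in $\Sp(n,1)$ that have isomorphic profinite completions and are pairwise not abstractly commensurable.
\end{mainthm}

\begin{rmk}
A hyperbolic group that is not residually finite was recently constructed in \cite{openai}, and we do not use that work. Lubotzky \cite{lubotzky} had observed that such a group would exist if a cocompact lattice in $\Sp(n,1)$ had the congruence subgroup property. Agol--Groves--Manning \cite{AGM} showed that any non-separable quasiconvex subgroup of a hyperbolic group would suffice. Theorem \ref{thm:galois} would be immediate if the congruence kernel were trivial. Our proofs are independent of the size of that kernel, and they do not determine it.
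\end{rmk}

\begin{rmk}
The use of conjugate varieties to produce groups with the same profinite completion goes back to Serre \cite{serre-conj}. Milne--Suh \cite{milne-suh} applied it to Shimura varieties, and Stover \cite{stover} used it to show that lattices in $\PU(n,1)$ are not profinitely rigid. The higher rank examples of Kammeyer--Kionke \cite{KK} rest on the congruence subgroup property. The lattices in Theorem \ref{thm:twins} are covered by neither approach.
\end{rmk}

{\bf Techniques.} The twistor space of a quaternionic hyperbolic manifold is a complex manifold. It is not algebraic \cite{GRT}, but it contains many ball quotients, and an automorphism of $\C$ acts on the finite covers of each of these. We prove that the corresponding balls, glued along special points, form a simply connected geometry. This lets us assemble the Galois actions. In group-theoretic terms it gives a presentation of $G_a(k)$, in the spirit of the amalgams of Borovoi for compact groups \cite{borovoi} and those of Phan type for finite groups \cite{GHS}. The actions fit together because the reciprocity law at the base point involves only the torus $T$, which is central in $B$.

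For Theorem \ref{thm:separability}, we use $\Theta$ to produce unexpected elements in an intersection of closures and in a centralizer. The link between such intersections and double cosets appears in work of Minasyan \cite{minasyan}. The link between goodness and conjugacy of elements of prime order appears in \cite{MZ}.

{\bf Section outline.} In \S\ref{sec:groups} we recall the completions and prove the presentation. In \S\ref{sec:shimura} we conjugate ball quotients. The two are combined in \S\ref{sec:galois} to prove Theorem \ref{thm:galois}. Theorem \ref{thm:separability} is proved in \S\ref{sec:separability}, and Theorems \ref{thm:double} and \ref{thm:twins} in \S\ref{sec:cocompact}, which ends with an example.

\section{Group theory of $G_a(k)$}\label{sec:groups}

Throughout this section $a$ has type $v$, and we write $G=G_a$ and $h=h_a$.

{\bf Completions.} Let $H$ be a linear algebraic group over $k$. For a compact open subgroup $K\subset H(\A)$, put $\Ga_K=H(k)\cap K$. We use the following standard facts about the arithmetic completion $\wh H$ of $H(k)$; see \cite[\S2.2]{PR-survey}.
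\begin{itemize}
\item The closure in $\wh H$ of an arithmetic subgroup $\Ga\subset H(k)$ is open, it is the profinite completion $\wh\Ga$, and $\wh\Ga\cap H(k)=\Ga$.
\item There is a continuous homomorphism $\pi:\wh H\to H(\A)$ with $\pi^{-1}(K)=\wh\Ga_K$. Its image is the closure $\ov H$ of $H(k)$. Its kernel is the congruence kernel $C(H)=\bigcap_K\wh\Ga_K$.
\item A homomorphism of algebraic $k$-groups induces a continuous homomorphism of completions.
\end{itemize}

\subsection{Unitary subgroups}\label{sec:unitary}

Write $D=E\oplus jE$, where $j\lambda=\bar\lambda j$ for $\lambda\in E$ and $-j^2\in k$ is totally positive. Decompose
\[h(x,y)=\pair{x,y}+j\,\om(x,y).\]
On the $(2n+2)$-dimensional $E$-space $V$, the form $\pair{\cdot,\cdot}$ is Hermitian and $\om$ is symplectic. One computes
\begin{equation}\label{eqn:j}
\pair{xj,y}=-j^2\,\om(x,y),\qquad \pair{xj,yj}=-j^2\,\ov{\pair{x,y}}.
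\end{equation}
Fix an embedding $\iota:E\to\C$ above $v$, and put $Y_\C=Y\otimes_{E,\iota}\C$ for an $E$-subspace $Y\subset V$. The words \emph{positive}, \emph{negative} and \emph{signature} refer to $\pair{\cdot,\cdot}$ on $V_\C$, which has signature $(2n,2)$.

Call a subspace \emph{Lorentzian} if it is nondegenerate of signature $(m,1)$ for some $m\ge0$. A subspace of a Lorentzian space is Lorentzian as soon as it contains a negative vector. Let $Y^\om$ denote the $\om$-orthogonal of $Y$. By (\ref{eqn:j}), $Y^\om$ is the Hermitian orthogonal of $Yj$, and $Yj$ has the same signature as $Y$. Hence
\begin{equation}\label{eqn:lorentz}
\text{if $Y$ is Lorentzian, then so is $Y^\om$.}
\end{equation}

Let $z_0=e_0E$. Its stabilizer in $G(k)$ is $B$. Let $\cU$ be the set of $\om$-isotropic $E$-subspaces $U\supsetneq z_0$. These are exactly the spaces $z_0\oplus U_+$ with $U_+\subset e_1D\oplus\cdots\oplus e_nD$ nonzero and $\om$-isotropic. In particular they are Lorentzian, and $\cU$ does not depend on $a$.

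On $U\in\cU$ the forms $h$ and $\pair{\cdot,\cdot}$ agree. An orthogonal basis of $U$ is therefore $h$-orthogonal, and $UD=U\otimes_ED$ is nondegenerate. Let $H_U$ be the unitary group of $U$. We embed it in $G$ by extending scalars to $D$ and acting trivially on $(UD)^\perp$. If $b\in B$ and $bU\subset U_1$ with $U_1\in\cU$, then conjugation by $b$ is a homomorphism
\[c_b:H_U\to H_{U_1}.\]

\begin{prop}[Presentation]\label{prop:presentation}
Let $P$ be the free product of $B$ and the groups $H_U(k)$, $U\in\cU$, modulo the following relations.
\begin{enumerate}
\item[(R1)] Each element of $B\cap H_U(k)$ has the same image from $B$ as from $H_U(k)$.
\item[(R2)] If $b\in B$, $bU\subset U_1$ and $g\in H_U(k)$, then the word $b\cdot g\cdot b^{-1}$ equals the element $c_b(g)$ of $H_{U_1}(k)$.
\end{enumerate}
Then the natural map $P\to G(k)$ is an isomorphism.
\end{prop}

We prove this using an action of $G(k)$ on a graph.

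\subsection{A simply connected graph}

A \emph{vertex} is a line $xE\subset V$ with $h(x,x)=a$. Two distinct vertices are \emph{adjacent} if they are $\om$-orthogonal. Call the resulting graph $Z$. By Witt's theorem, $G(k)$ is transitive on the vertices, and $H_U(k)$ is transitive on the vertices contained in $U$. Let $\Om(Y)$ be the space of negative lines in $Y_\C$.

\begin{lem}\label{lem:connected}
Let $Y\subset V$ be an $E$-subspace that is nondegenerate for $\pair{\cdot,\cdot}$ and contains a negative vector.
\begin{enumerate}[(a)]
\item If $\dim Y\ge2$, then the vertices in $Y$ are dense in $\Om(Y)$.
\item If $\dim Y\ge4$ and $\om$ is nondegenerate on $Y$, then the vertices in $Y$ span a connected subgraph of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The function $\pair{x,x}$ on $Y$ is a nondegenerate quadratic form over $k$ in at least four variables. It therefore represents $a$ at the finite places, and it does so at the real places by the signs. By Hasse--Minkowski the affine quadric $\pair{x,x}=a$ has a $k$-point. Its $k$-points are then dense in its $k_v$-points.

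(b) The space $\Om(Y)$ is connected. By (a), it suffices to show that the vertices in $Y$ near any given $y_0\in\Om(Y)$ lie in a single component of the subgraph.

Choose $u_0\in\Om(Y)$ that is distinct from $y_0$ and $\om$-orthogonal to it. For distinct lines $u,y\subset Y_\C$, the space $(u+y)^\om\cap Y_\C$ has dimension $\dim Y-2\ge2$ and varies continuously with $(u,y)$. At $(u_0,y_0)$ it contains $y_0$, so it contains a negative vector for all nearby pairs. Fix a vertex $u\subset Y$ near $u_0$, and let $y\subset Y$ be any vertex near $y_0$. The space $(u+y)^\om\cap Y$ lies in $y^\om$, so it is Lorentzian by (\ref{eqn:lorentz}). By (a) it contains a vertex. Thus $y$ is within distance two of $u$ in the subgraph.
\end{proof}

A map of graphs is a \emph{covering} if it sends the neighbors of each vertex bijectively to the neighbors of its image.

\begin{lem}[Simple connectivity]\label{lem:simply}
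Let $q:\wt Z\to Z$ be a covering with $\wt Z$ nonempty and connected. Suppose every lift of every triangle of $Z$ is a closed path. Then $q$ is bijective.
\end{lem}

\begin{proof}
Put $F_z=q^{-1}(z)$. Lifting a path from $z$ to $z'$ gives a bijection $F_z\to F_{z'}$, which we call transport. We allow paths to have constant steps. The plan is to build a covering space of $\Om=\Om(V)$ from these bijections.

Call a pair or triple of points of $\Om$ \emph{Lorentzian} if the lines are linearly independent and their span is Lorentzian. This is an open condition. Adjacent vertices form a Lorentzian pair, because their span is a $G(k)$-translate of a member of $\cU$.

{\it Claim $1$.} If $(z,z')$ is a Lorentzian pair of vertices, then $Y=(z+z')^\om$ contains a vertex $y$, and the transport $m_{z,z'}:F_z\to F_{z'}$ along $z,y,z'$ does not depend on $y$.

{\it Proof of Claim $1$.} By (\ref{eqn:lorentz}), $Y$ is Lorentzian of dimension $2n\ge4$, so it contains a vertex. If $z,z'$ are adjacent, then $m_{z,z'}$ is the transport along the edge between them, by the hypothesis on triangles. Otherwise $\om$ is nondegenerate on $Y$. Adjacent vertices $y,y'\subset Y$ give the same transport, because of the triangles $z,y,y'$ and $z',y,y'$. The claim now follows from Lemma \ref{lem:connected}(b).

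{\it Claim $2$.} If $(z_1,z_2,z_3)$ is a Lorentzian triple of vertices, then $m_{z_2,z_3}\,m_{z_1,z_2}=m_{z_1,z_3}$.

{\it Proof of Claim $2$.} The space $(z_1+z_2+z_3)^\om$ is Lorentzian of dimension $2n-1\ge3$. It contains a vertex, and we may compute all three maps through this one vertex.

For $y\in\Om$, the Hermitian orthogonal $y^\perp$ has signature $(2n,1)$. A pair $(y,z)$ is Lorentzian if and only if $z$ projects to a positive line in $y^\perp$. A triple $(y,z,z')$ is Lorentzian if and only if $z+z'$ projects to a positive definite plane. For a vertex $z=xE$, define
\[O_z=\{y\in\Om:(z,y)\text{ is Lorentzian}\}.\]
This set consists of the lines spanned by $x+w$, where $w\in z^\perp$ and $0<\pair{w,w}<-\pair{x,x}$. So $O_z$ is nonempty, open and connected. The sets $O_z$ cover $\Om$ because the vertices are dense.

{\it Claim $3$.} The function $y\mapsto m_{y,z'}\,m_{z,y}$, defined on the vertices in $O_z\cap O_{z'}$, extends to a locally constant function on $O_z\cap O_{z'}$.

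{\it Proof of Claim $3$.} Fix $y_0=\C x\in O_z\cap O_{z'}$. The vectors in $y_0^\perp$ orthogonal to the projections of $z$ and $z'$ form a space of dimension at least $2n-1\ge3$. This space contains a positive vector $w$. For small $\epsilon>0$, the line through $x+\epsilon w$ is negative, and it forms a Lorentzian triple with $(y_0,z)$ and also with $(y_0,z')$. By openness there is a vertex $z''$ such that $(y,z,z'')$ and $(y,z',z'')$ are Lorentzian for all $y$ near $y_0$. For vertices $y$ near $y_0$, Claim 2 gives
\[m_{y,z'}\,m_{z,y}=m_{y,z'}\,m_{z'',y}\,m_{z,z''}=m_{z'',z'}\,m_{z,z''},\]
which does not depend on $y$. This proves Claim 3.

Since $m_{y,z}=m_{z,y}^{-1}$, the functions of Claim 3 satisfy the cocycle condition at vertices, hence everywhere. They glue the spaces $O_z\times F_z$ into a nonempty covering space of $\Om$. Orthogonal projection to a negative definite plane gives a deformation retraction of $\Om$ onto $\C P^1$. So $\Om$ is simply connected, and the covering space has a section. On the connected set $O_z$ this section is a constant $s(z)\in F_z$.

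Let $z,z'$ be adjacent, and choose a vertex $y$ with $(z,z',y)$ Lorentzian. Then
\[s(z')=m_{y,z'}\,m_{z,y}\,s(z)=m_{z,z'}\,s(z),\]
so $s(z)$ and $s(z')$ are adjacent. It follows that the image of the section $s$ of $q$ is a union of components of $\wt Z$. Hence it is all of $\wt Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:presentation}]
The groups $B$ and $H_U(k)$ embed in $P$, since they embed in $G(k)$. Let $\wt Z=P/B$, with base point $\tilde z_0$. Join $p\tilde z_0$ to $pg\tilde z_0$ whenever $p\in P$ and $g\in H_U(k)\setminus B$ for some $U\in\cU$. This graph is connected. By (R2), the neighbors of $\tilde z_0$ are exactly the points $g\tilde z_0$ with $g$ as above. Define $q:\wt Z\to Z$ by $p\tilde z_0\mapsto pz_0$. We check the hypotheses of Lemma \ref{lem:simply}. By equivariance it is enough to do so at $\tilde z_0$.

If $z$ is adjacent to $z_0$, then $z_0+z\in\cU$, and there is $g_z\in H_{z_0+z}(k)$ with $g_zz_0=z$. Suppose $g\in H_U(k)$ also sends $z_0$ to $z$. Then $z_0+z\subset U$. By (R2) with $b=1$, the element $g_z^{-1}g$ of $P$ lies in $H_U(k)$. It fixes $z_0$, so it lies in $B$ by (R1). Thus $g_z\tilde z_0$ is the only neighbor of $\tilde z_0$ over $z$, and $q$ is a covering.

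If $z_0,z,z'$ is a triangle, then $U=z_0+z+z'$ belongs to $\cU$, and $g_z^{-1}g_{z'}$ lies in $H_U(k)\setminus B$. So $g_z\tilde z_0$ and $g_{z'}\tilde z_0$ are adjacent.

By Lemma \ref{lem:simply}, the map $P/B\to G(k)/B$ is bijective. Hence so is $P\to G(k)$.
\end{proof}

We also need generators for the smaller groups $G_W=G_{a,W}$.

\begin{lem}\label{lem:generation}
Let $W\ni e_0$ be a $D$-subspace with $\dim_DW\ge2$. Then $G_W(k)$ is generated by $B\cap G_W(k)$ and the groups $H_U(k)$ with $U\subset W$.
\end{lem}

\begin{proof}
Consider the orbit of $z_0$ under the subgroup they generate. It contains every neighbor of $z_0$ in $W$. By Lemma \ref{lem:connected}(b) it therefore contains every vertex in $W$. The subgroup also contains the stabilizer of $z_0$ in $G_W(k)$, so it is all of $G_W(k)$.
\end{proof}

\section{Conjugation of ball quotients}\label{sec:shimura}

For $U\in\cU$, the space $\Om(U)$ is a complex ball. Embed $T$ in $H_U$ as the unitary group of $z_0$. Consider the homomorphism
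\[\C^\times\to T(k\otimes\R)\]
that is $\zeta\mapsto\zeta/\bar\zeta$ at $v$ (using $\iota$) and is trivial at the other real places. Let $\mu$ be the associated cocharacter. The conjugacy class of this homomorphism under $H_U(k\otimes\R)$ is identified with $\Om(U)$. It is a Shimura datum of abelian type for $R_{k/\Q}H_U$, and $z_0$ is a special point. The Shimura variety is the complex scheme
\[S_U=\varprojlim_K\ H_U(k)\backslash\big(\Om(U)\times H_U(\A)/K\big).\]
The group $H_U(\A)$ acts on it by right translation. The points $[z_0,g]$ are dense at each finite level, by real approximation. What matters for us is that the pair $(T,\mu)$ is the same for all $U$.

Below, a prime marks the corresponding objects for $a'$ of type $v'$ and an embedding $\iota':E\to\C$ above $v'$.

\begin{prop}[Reciprocity at the base point]\label{prop:reciprocity}
Consider the following property of a pair $(a',t)$ with $a't\bar t=a$.
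\begin{enumerate}
\item[$(*)$] There are $\sigma\in\Aut(\C)$ and $\iota'$ such that, for every $U\in\cU$, there is a $\sigma$-semilinear isomorphism of schemes $\varphi_U:S_U\to S_U'$ that sends $[z_0,1]$ to $[z_0,1]$ and intertwines translation by $g$ with translation by $\tau g\tau^{-1}$.
\end{enumerate}
This property holds for $(a,t)$ for every $t\in T(\A)$. For every real place $v'$, it holds for some $(a',t)$ with $a'$ of type $v'$.
\end{prop}

\begin{proof}
The reflex field of $(T,\mu)$ is $\iota E$, and the reflex norm is $s\mapsto s/\bar s$. By the existence of canonical models \cite[\S2.2, \S2.7]{deligne}, $S_U$ has a model over $\iota E$ with the following properties. The translations are defined over $\iota E$. If $\sigma\in\Aut(\C/\iota E)$ extends the Artin symbol of a finite idele $s$, then
\[\sigma[z_0,1]=[z_0,(s/\bar s)^{\pm1}],\]
where the sign is a matter of convention and does not depend on $U$. By Hilbert's Theorem 90, any $t\in T(\A)$ is of the form $(s/\bar s)^{\pm1}$. Let $\varphi_U$ be the action of the corresponding $\sigma$, followed by translation by $\tau^{-1}$. This proves the first assertion.

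For the second, choose $\sigma$ so that $\iota'=\sigma\iota$ lies above $v'$. We use Langlands's conjecture on conjugates of Shimura varieties, which is a theorem of Milne--Shih, Borovoi and Milne \cite[II.4.1, II.4.2]{milne}. It states the following. Given a Shimura datum $(H,X)$ and a special point $x$, the cocharacter $\mu_x$ defines a homomorphism from the Serre group to the adjoint group of $H$. The automorphism $\sigma$ determines a torsor under the Serre group together with a finite adelic point. Twisting by the torsor gives a group ${}^\sigma H$, and the point gives an isomorphism $g\mapsto{}^\sigma g$ of finite adelic groups. The cocharacter $\sigma\mu_x$ defines a Shimura datum for ${}^\sigma H$, with a special point ${}^\sigma x$. The $\sigma$-conjugate of the first Shimura variety is isomorphic to the second, by a map that sends $\sigma[x,1]$ to $[{}^\sigma x,1]$ and intertwines $g$ with ${}^\sigma g$.

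In our case $T(k\otimes\R)$ is compact, so $\mu$ defines a homomorphism from the Serre group to $R_{k/\Q}T$. Hence all the groups $H_U$ are twisted by one $T$-torsor with one adelic point. Every $T$-torsor has the form $\{t:a't\bar t=a\}$ for some $a'\in k^\times$. The twist of $H_U$ is then the unitary group of $U$ for $h_{a'}$. If $t$ is the adelic point, then ${}^\sigma g=\tau g\tau^{-1}$.

It remains to determine the signs of $a'$. The cocharacter $\sigma\mu$ is the one defined by $\iota'$. By the axioms of a Shimura datum, the twisted group is compact at the real places other than $v'$, and $\diag(-1,1,\ldots,1)$ induces a Cartan involution at $v'$. Since $U_+$ is nonzero and totally positive definite, $a'$ has type $v'$.
\end{proof}

Next we pass from congruence covers to all finite covers.

\begin{prop}\label{prop:theta}
Suppose $(a',t)$ satisfies $(*)$. Then there are isomorphisms of topological groups $\theta_U:\wh H_U\to\wh H_U'$, for $U\in\cU$, such that
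\begin{enumerate}[(1)]
\item $\pi(\theta_U(y))=\tau\,\pi(y)\,\tau^{-1}$ for $y\in\wh H_U$;
\item $\theta_U(b)=b$ for $b\in B\cap H_U(k)$;
\item $\theta_{U_1}\circ c_b=c_b\circ\theta_U$ whenever $b\in B$ and $bU\subset U_1$.
\end{enumerate}
\end{prop}

\begin{proof}
We drop the index $U$ when only one subspace is involved. The component of $S$ through $[z_0,1]$ is $S^\circ=\varprojlim_K\Ga_K\backslash\Om(U)$. Its stabilizer in $H(\A)$ is $\bigcap_KH(k)K=\ov H$. Put
\[\wt S=\varprojlim_\Ga\ \Ga\backslash\Om(U),\]
where $\Ga$ runs over all neat arithmetic subgroups of $H(k)$. Let $\tilde o\in\wt S$ be the image of $z_0$.

These subgroups act freely on the ball. By the Riemann existence theorem, $\wt S$ is the universal pro-\'etale cover of the variety $\Ga_K\backslash\Om(U)$ for each small $K$, with deck group $\wh\Ga_K$. It is therefore also the universal pro-\'etale cover of $S^\circ$, with deck group $C(H)$.

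The action of $H(k)$ on the ball induces an action on $\wt S$. On $\Ga_K$ this is the action by deck transformations, so it extends to $\wh H$. For $g\in H(k)$ we have $[gx,1]=[x,g^{-1}]$. Hence each $y\in\wh H$ covers translation by $\pi(y)^{-1}$ on $S^\circ$. Because $C(H)$ is the deck group, we obtain two facts.
\begin{itemize}
\item For $g\in\ov H$, each lift to $\wt S$ of translation by $g^{-1}$ is the action of exactly one element of $\pi^{-1}(g)$.
\item An element $y\in\wh H$ is determined by $\pi(y)$ and $y\tilde o$.
\end{itemize}

The map $\varphi$ takes $S^\circ$ to $S'^\circ$, so $\tau\ov H\tau^{-1}=\ov{H'}$. It lifts uniquely to an isomorphism $\wt\varphi:\wt S\to\wt S'$ with $\wt\varphi(\tilde o)=\tilde o'$. Define $\theta(y)$ to be the element over $\tau\pi(y)\tau^{-1}$ that acts as $\wt\varphi\,y\,\wt\varphi^{-1}$. This is an isomorphism of groups satisfying (1). On the open subgroup $\wh\Ga_K$ it is the isomorphism of \'etale fundamental groups induced by $\varphi$, so it is a homeomorphism.

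If $b\in B\cap H(k)$, then the same matrix lies in $H'(k)$. It commutes with $\tau$ and fixes both base points. Thus $\theta(b)$ and $b$ have the same image under $\pi$, and both fix $\tilde o'$. This proves (2).

For (3), note that $c_b$ is the identity on $T$. So it induces morphisms of Shimura varieties $\beta:S_U\to S_{U_1}$ and $\beta':S'_U\to S'_{U_1}$, given by $[x,g]\mapsto[bx,bgb^{-1}]$. Since $b$ commutes with $\tau$, the maps $\varphi_{U_1}\beta$ and $\beta'\varphi_U$ agree on the points $[z_0,g]$. By density they are equal. The lifts that preserve base points then satisfy $\wt\varphi_{U_1}\wt\beta=\wt\beta'\wt\varphi_U$. The maps $\wt\beta$ and $\wt\beta'$ are induced by $x\mapsto bx$, so they are $c_b$-equivariant. Therefore, for $y\in\wh H_U$,
\[\theta_{U_1}(c_by)\,\tilde o'=\wt\varphi_{U_1}\wt\beta(y\tilde o)=\wt\beta'\wt\varphi_U(y\tilde o)=c_b(\theta_Uy)\,\tilde o'.\]
By (1), the elements $\theta_{U_1}(c_by)$ and $c_b(\theta_Uy)$ also have the same image under $\pi$. Hence they are equal.
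\end{proof}

\section{Proof of Theorem \ref{thm:galois}}\label{sec:galois}

By Proposition \ref{prop:reciprocity}, it suffices to show that a pair $(a',t)$ satisfying $(*)$ lifts. Write $G=G_a$ and $G'=G_{a'}$. Let $i_U:\wh H_U\to\wh G$ and $i_U':\wh H_U'\to\wh G'$ be the natural maps. We do not need them to be injective.

\underline{Step 1}: a homomorphism on rational points. Map $B$ to $\wh G'$ by the inclusion, and map $H_U(k)$ to $\wh G'$ by $i'_U\theta_U$. Parts (2) and (3) of Proposition \ref{prop:theta} say that these maps respect (R1) and (R2). By Proposition \ref{prop:presentation}, they define a homomorphism
\[f:G(k)\to\wh G'.\]
We have $\pi(f(g))=\tau g\tau^{-1}$ for all $g\in G(k)$, because this holds on the generators.

\underline{Step 2}: continuity. Let $K\subset G(\A)$ be compact and open. Then $f$ maps $\Ga_K$ into the profinite open subgroup $\pi^{-1}(\tau K\tau^{-1})$. So the preimage under $f$ of any open subgroup of $\wh G'$ contains a finite-index subgroup of $\Ga_K$. Thus $f$ is continuous for the arithmetic topology, and it extends to a continuous homomorphism $\Theta:\wh G\to\wh G'$. By density, $\Theta$ covers conjugation by $\tau$, and $\Theta i_U=i_U'\theta_U$ on all of $\wh H_U$.

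\underline{Step 3}: the inverse. The isomorphisms $\theta_U^{-1}$ satisfy (1)--(3) with $a$ and $a'$ exchanged and $\tau$ inverted. They therefore give $\Theta':\wh G'\to\wh G$, which is the identity on $B$ and satisfies $\Theta'i_U'=i_U\theta_U^{-1}$. The composition $\Theta'\Theta$ is the identity on $B$ and on each $H_U(k)$. Hence it is the identity on $G(k)$, and so on $\wh G$. In the same way $\Theta\Theta'$ is the identity.

Condition (a) of Definition \ref{defn:lifts} holds by construction. If $U\subset W$, then $\Theta$ maps $H_U(k)$ into the closure of $H_U'(k)\subset G'_W(k)$. So condition (b) follows from Lemma \ref{lem:generation}.\qed

\section{Proof of Theorem \ref{thm:separability}}\label{sec:separability}

We may assume that the given lattice is commensurable with the arithmetic subgroups of $G(k)$, where $G=G_a$. Let $\HH$ be quaternionic hyperbolic $n$-space, the space of negative quaternionic lines in $V\otimes_kk_v$. Let $o\in\HH$ be the line spanned by $e_0$. The element
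\[r=\diag(-1,1,\ldots,1)\in B\]
acts as the geodesic symmetry at $o$. Its centralizer $L\subset G$ is the block diagonal subgroup, and $L(k)$ is the stabilizer of $o$ in $G(k)$.

For $i=1,2$, put $W_i=e_0D\oplus e_iD$ and $G_i=G_{W_i}$. Then $G_1\cap G_2\subset L$. Let $X_i\subset\HH$ be the totally geodesic subspace defined by $W_i$. It is a quaternionic hyperbolic line, that is, a real hyperbolic 4-space. The lines $X_1$ and $X_2$ meet orthogonally at $o$.

The next lemma is the only place in this section where Theorem \ref{thm:galois} is used.

\begin{lem}\label{lem:y}
There are $y\in\wh G$ and a compact open subgroup $K\subset G(\A)$ such that $y$ commutes with $r$, $y$ lies in the closures of both $G_1(k)$ and $G_2(k)$, and
\begin{equation}\label{eqn:y}y\notin L(k)\,\wh\Ga_K.\end{equation}
\end{lem}

\begin{proof}
Choose $t\in T(\A)$ that differs from $\pm1$ at one place $w$ and equals $1$ at all other places. Let $\Theta$ be the automorphism of $\wh G$ given by Theorem \ref{thm:galois}(i). Choose $u\in D\setminus E$ of reduced norm one, and put
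\[g=\diag(u,1,\ldots,1),\qquad y=\Theta(g)\,g^{-1}.\]
The element $g$ commutes with $r$ and lies in $G_1(k)\cap G_2(k)$. By conditions (a) and (b), $y$ commutes with $r$ and lies in both closures.

We have $\pi(y)=\diag(tut^{-1}u^{-1},1,\ldots,1)$. This is trivial away from $w$. It is nontrivial at $w$, because the centralizer of $t_w$ in $D\otimes k_w$ is $E\otimes k_w$. So $\pi(y)\notin L(k)$. Since $L$ is compact at every real place, $L(k)$ is discrete, hence closed, in $G(\A)$. Therefore $\pi(y)\notin L(k)K$ for small $K$.
\end{proof}

Fix a large number $R$. Passing to a finite-index subgroup of the given lattice, we may assume that $\Ga\subset\Ga_K$, that $\Ga$ is neat and normalized by $r$, and that every nontrivial element of $\Ga$ moves $o$ by more than $R$. This loses nothing. A subgroup that is not separable in $\Ga$ is not separable in any larger group, and goodness is a commensurability invariant \cite[\S3]{GJZ}.

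\subsection{A non-separable subgroup}\label{sec:nonsep}

Put $\De_i=\Ga\cap G_i(k)$ and $\De=\pair{\De_1,\De_2}$. Each $\De_i\backslash X_i$ is a hyperbolic 4-manifold of finite volume, and it is closed if $\Ga$ is cocompact.

We use a standard property of $\HH$. There is a constant $c$ such that the following holds for all large $R$. Suppose a broken geodesic has right angles at its breaks, and all its segments other than the first and last are longer than $R$. Then it is within Hausdorff distance $c$ of a geodesic, and the distance between its endpoints is at least its length minus $c$ times the number of breaks. We take $R>2c$.

An alternating product $\ga=d_1\cdots d_m$ of nontrivial elements of $\De_1$ and $\De_2$ gives such a broken geodesic, through the points $o,d_1o,d_1d_2o,\ldots,\ga o$. Hence $\De=\De_1*\De_2$. If $d_1\notin\De_i$ and $d_m\notin\De_{i'}$, then we can prolong this path, again at right angles, so that it starts at any point of $X_i$ and ends at any point of $\ga X_{i'}$. This has two consequences.

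First, the set $\cT=\De\cdot(X_1\cup X_2)$ is quasiconvex. So the convex hull of the limit set of $\De$ lies in a bounded neighborhood of $\cT$. The quotient of any such neighborhood by $\De$ has finite volume, and it is compact if $\Ga$ is cocompact. Thus $\De$ is geometrically finite \cite{bowditch}, and it is quasiconvex in the cocompact case.

Second, since $mR-(m+1)c>0$ for $m\ge1$,
\begin{equation}\label{eqn:meet}
\text{if $\ga\in\De$ and $X_1\cap\ga X_2\ne\varnothing$, then $\ga\in\De_1\De_2$.}
\end{equation}

Now let $y$ be as in Lemma \ref{lem:y}. Since $\wh\Ga$ is open, for each $i$ we can write $y=g_i\delta_i$ with $g_i\in G_i(k)$ and $\delta_i$ in the closure of $\De_i$. The element
\[\ga_0=g_1^{-1}g_2=\delta_1\delta_2^{-1}\]
lies in $G(k)\cap\wh\Ga=\Ga$, and it lies in the closure of $\De$.

Suppose that $\ga_0\in\De$. The line $\ga_0X_2=g_1^{-1}X_2$ meets $X_1$ at $g_1^{-1}o$. By (\ref{eqn:meet}), $\ga_0=d_1d_2$ with $d_i\in\De_i$. Then
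\[g_1d_1=g_2d_2^{-1}\in G_1(k)\cap G_2(k)\subset L(k),\]
so $y=(g_1d_1)(d_1^{-1}\delta_1)\in L(k)\wh\Ga$. This contradicts (\ref{eqn:y}). Hence $\ga_0\notin\De$, and $\De$ is not separable. This proves (i).

\subsection{Conjugacy separability and goodness}

Let $\Lam=\Ga\rtimes\pair r$. Write $y=g\delta$ with $g\in G(k)$ and $\delta\in\wh\Ga$. By (\ref{eqn:y}),
\begin{equation}\label{eqn:g}g\notin L(k)\,\Ga.\end{equation}
Since $y$ commutes with $r$, we have
\[r':=g^{-1}rg=\delta r\delta^{-1}\in G(k)\cap\wh\Lam=\Lam.\]
So the involutions $r,r'\in\Lam$ are conjugate in every finite quotient of $\Lam$. If they were conjugate in $\Lam$, then $r'=\ga r\ga^{-1}$ for some $\ga\in\Ga$. This would give $g\ga\in L(k)$, contrary to (\ref{eqn:g}). This proves (ii).

For (iii), let $M=\Ga\backslash\HH$, with the action of $\Z/2\Z$ induced by $r$. Then $H^*(\Lam;\F_2)$ is the equivariant cohomology of $M$. The images $p,p'\in M$ of $o$ and $g^{-1}o$ are isolated fixed points, and they are distinct by (\ref{eqn:g}). Restriction to $p$ and to $p'$ in equivariant cohomology is restriction to the subgroups $\pair r$ and $\pair{r'}$.

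Let $\xi\in H^{4n}(\Lam;\F_2)$ be the image of the equivariant Thom class of $p\subset M$. Its restriction to $p$ is the top Stiefel--Whitney class of $4n$ copies of the sign representation, which is the nonzero element of $H^{4n}(\Z/2\Z;\F_2)$. Its restriction to $M\setminus\{p\}$, and so to $p'$, is zero. On the other hand, a class pulled back from a finite quotient of $\Lam$ has equal restrictions to $\pair r$ and $\pair{r'}$, because $r$ and $r'$ are conjugate in that quotient. So $\xi$ is not in the image of $H^{4n}(\wh\Lam;\F_2)$. Hence $\Lam$ is not good, and neither is $\Ga$.\qed

\section{Cocompact examples}\label{sec:cocompact}

\subsection{Proof of Theorem \ref{thm:double}}

Keep the notation of \S\ref{sec:nonsep}, and assume that $\Ga$ is cocompact. Before choosing $R$, fix a neat congruence subgroup $\Ga_0$ such that $X_2\notin\Ga_0X_1$. Any sufficiently deep principal congruence subgroup will do, because the orthogonal projections to $W_1$ and $W_2$ are distinct integral matrices. We take $\Ga\subset\Ga_0$.

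An element of $\Ga_0$ that preserves $X_i$ acts with finite order on the totally definite space $W_i^\perp$, so it acts trivially there. Hence the stabilizer of $X_i$ in $\Ga$ is $\De_i$.

Distinct quaternionic lines do not share a geodesic. So the stabilizers of $X_1$ and $X_2$ form a malnormal family of quasiconvex subgroups of $\Ga_0$. Consequently there is $\ell$, independent of $R$, such that the $c$-neighborhoods of two distinct lines in $\Ga_0\cdot\{X_1,X_2\}$ meet in a set of diameter at most $\ell$. Choose $R$ with $R/2-c>\ell$.

{\it Claim.} The subgroup $\De$ is malnormal in $\Ga$.

{\it Proof of the claim.} A nontrivial element of $\De$ either preserves a line of $\cT$ or preserves a bi-infinite broken geodesic in $\cT$ of the kind used in \S\ref{sec:nonsep}. So its axis is covered by intervals of length at least $R-2c$, each lying within $c$ of a single line of $\cT$. Suppose the element also lies in $\ga\De\ga^{-1}$, where $\ga\in\Ga$. Then the same holds with $\ga\cT$ in place of $\cT$. So some interval of length $R/2-c$ lies within $c$ of a line of $\cT$ and of a line of $\ga\cT$. These two lines coincide, by the choice of $R$. Thus $dX_i=\ga d'X_{i'}$ for some $d,d'\in\De$. It follows that $i=i'$ and $d^{-1}\ga d'\in\De_i$, so $\ga\in\De$. This proves the claim.

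The double $\Ga*_\De\Ga$ is torsion-free. Since $\De$ is quasiconvex and malnormal, the double is hyperbolic by the Bestvina--Feighn combination theorem \cite{BF}. We finish as in \cite{LN}. The two copies of $\ga_0$ are distinct in the double, because $\ga_0\notin\De$. But two homomorphisms from $\Ga$ to a finite group that agree on $\De$ also agree on its closure, which contains $\ga_0$. So the two copies have the same image in every finite quotient.\qed

\subsection{Proof of Theorem \ref{thm:twins}}

The group $G_{a'}$ depends only on the type of $a'$, so Theorem \ref{thm:galois}(ii) gives an isomorphism of topological groups $\Theta:\wh G_a\to\wh G_{a'}$. If $\Ga\subset G_a(k)$ is arithmetic, then $\Theta(\wh\Ga)$ is a compact open subgroup. Hence
\[\Ga'=\Theta(\wh\Ga)\cap G_{a'}(k)\]
is arithmetic and is dense in $\Theta(\wh\Ga)$. This shows $\wh{\Ga'}=\Theta(\wh\Ga)\cong\wh\Ga$.

For the second assertion we may assume $d\ge3$. Let $k$ be a totally real field of degree $d$ whose Galois closure has group $S_d$, and let $v_1,\ldots,v_d:k\to\R$ be its embeddings. The first assertion gives lattices $\Ga_1,\ldots,\Ga_d$ in $\Sp(n,1)$, of types $v_1,\ldots,v_d$, with a common profinite completion. They are cocompact since $k\ne\Q$. After passing to an open subgroup of the common completion, we may assume that all of them are torsion-free.

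The adjoint trace field of $\Ga_i$ is $v_i(k)\subset\R$ \cite[Lem.\ 2.6]{PR-weak}. By Mostow rigidity, this subfield is an invariant of abstract commensurability. The subfields $v_i(k)$ are distinct, because $k$ has no nontrivial automorphism.\qed

\begin{example}
Let $k=\Q(\alpha)$, where $\alpha^3-\alpha^2-3\alpha+1=0$, and let $D=(-1,-1)_k$. The polynomial has discriminant $148$, so $k$ is totally real and is not Galois over $\Q$. Its roots are approximately $-1.48$, $0.31$ and $2.17$. The elements
\[\alpha,\qquad\alpha(\alpha-1),\qquad1-\alpha\]
therefore have three different types. The corresponding forms $\pair{a,1,1}$ define three commensurability classes of closed quaternionic hyperbolic 8-manifolds. One can choose a manifold from each class so that the three fundamental groups have the same finite quotients.
\end{example}

\end{document}
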